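\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,array}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Net}{\mathcal{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\blin}{\beta_{\mathrm{lin}}}
\newcommand{\bhom}{\beta_{\mathrm{hom}}}
\newcommand{\bsum}{\beta_{\mathrm{sum}}}
\newcommand{\from}[1]{\left[\mbox{from #1}\right]}

\title{A Class of Graphs with Short Index Codes\\ but No Short Linear Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $n$, an undirected graph on $n$ vertices is constructed which has a binary index code of length $n^{o(1)}$, while every vector linear index code for it, over every field, has rate at least $n^{1-o(1)}$. The exponent of the largest possible gap between linear and non-linear index coding is therefore one. The same lower bound is shown to hold for all codes whose encoder is a group homomorphism, even when different messages use different groups. Codes that apply an arbitrary function to each message and add the results in an Abelian group are shown to need rate $n^{1/2-o(1)}$. As a consequence, there are solvable networks with $n$ unicast sessions whose linear capacity over all module alphabets is $n^{-1+o(1)}$.
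\end{abstract}

\section{Introduction}\label{sec:intro}

Every \textit{graph} in this paper is finite, simple, and undirected. Each vertex $v$ of a graph $\G$ with vertex set $V$ is a \textit{receiver}. It demands a \textit{message} $x_v$ from a finite set $X_v$ with at least two elements, and it already knows the messages of its neighbors. A sender who knows all the messages makes one broadcast.

An \textit{index code} for $\G$ is a function $E$ on $\prod_{v\in V}X_v$ such that, for every $v$, the \textit{codeword} $E(x)$ and the messages of the neighbors of $v$ together determine $x_v$. The \textit{rate} of the code is
\[
\frac{\log|\mathrm{im}\,E|}{\min_{v}\log|X_v|},
\]
where $\mathrm{im}\,E$ is the set of codewords. Smaller rates are better. A code is called
\begin{itemize}[noitemsep]
\item[--] \textit{binary of length $b$} if each message is one bit and each codeword is a string of $b$ bits,
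\item[--] \textit{linear} if every $X_v$ equals $\F^k$, for one finite field $\F$ and one $k\ge1$, and $E$ is an $\F$-linear map (the code is \textit{scalar} if $k=1$),
\item[--] \textit{homomorphic} if every $X_v$ is a group and $E$ is a group homomorphism,
\item[--] a \textit{sum code} if $E(x)=\sum_v\phi_v(x_v)$, where the $\phi_v$ are arbitrary functions into a common Abelian group.
\end{itemize}
No restriction is placed on how the receivers decode.

Linear codes over fields, rings, and modules are both homomorphic codes and sum codes. So is any scheme that splits the messages into parts and serves different parts, or different sets of receivers, with linear codes over different fields. Sum codes also include checksums that are not homomorphisms, such as the sum modulo $3$ of a collection of bits.

We write $\ell(\G)$ for the least length of a binary code for $\G$. We write $\blin(\G)$, $\bhom(\G)$, and $\bsum(\G)$ for the infimum of the rates of its linear, homomorphic, and sum codes. The infimum over all codes is the \textit{broadcast rate} $\beta(\G)$. If $\G$ has $n$ vertices, then
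\begin{equation}\label{eq:trivial}
1\le\beta(\G)\le\bhom(\G)\le\blin(\G)\le n
\qquad\text{and}\qquad
\beta(\G)\le\ell(\G).
\end{equation}
Thus restricting to linear codes costs a factor of at most $n$. Our subject is how much of this factor can really be lost.

\subsection{Previous work}

Index coding was introduced by Birk and Kol \cite{BK}. Bar-Yossef, Birk, Jayram, and Kol \cite{BBJK} identified the best scalar linear code over $\F_2$ with the minrank of the graph, a parameter due to Haemers \cite{Haemers}, and conjectured that no binary code is shorter. The broadcast rate was studied by Alon, Hassidim, Lubetzky, Stav, and Weinstein \cite{AHLSW}.

Lubetzky and Stav \cite{LS} disproved the conjecture. Building on the set systems of Frankl and Wilson \cite{FW} and Alon \cite{Alon}, they found graphs whose minrank over $\F_2$ is at least $n^{1-\epsilon}$ and which have a binary code of length $n^{\epsilon}$. That short code is linear over another field. Against scalar linear codes over all fields simultaneously, they obtained a gap of $n^{1/2-\epsilon}$. Their argument adapts to vector codes, and $n^{1/2-o(1)}$ is the largest gap against all fields that we know of in the literature.

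For networks, Dougherty, Freiling, and Zeger \cite{DFZ} showed that vector linear codes over all fields and modules can fail, by joining two networks that require different characteristics. El Rouayheb, Sprintson, and Georghiades \cite{ESG} carried this over to index coding. Blasiak, Kleinberg, and Lubetzky \cite{BKL} amplified such examples with lexicographic products and obtained a gap of $n^{\epsilon}$ for some fixed $\epsilon>0$. Lovett \cite{Lovett} gave another construction with an unbounded gap. Bukh and Cox \cite{BC} showed that the vector version of minrank, the fractional Haemers bound, can differ by an arbitrarily large factor from one characteristic to the others.

Wider classes of algebraic codes have also been considered. Chan and Grant \cite{CG} showed that Abelian group codes do not always achieve network capacity. Khazaei \cite{Khazaei} recently compared the entropy cones of mixed-linear, Abelian, and homomorphic random variables. Integer checksums are known to outperform linear schemes in several other problems, for example in the work of Con and Tamo \cite{CT} on repair and of Yekhanin \cite{Yekhanin} on codes of fixed distance. This is our reason for including sum codes.

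\subsection{Our contributions}

We construct a graph $\G_2(n)$ on $n$ vertices for each $n\ge2$. Theorem~\ref{thm:main} shows that
\[
\ell(\G_2(n))=n^{o(1)},\qquad
\bhom(\G_2(n))=n^{1-o(1)},\qquad
\bsum(\G_2(n))\ge n^{1/2-o(1)}.
\]
By \eqref{eq:trivial}, the first two statements determine the largest gap between linear and unrestricted codes up to a factor $n^{o(1)}$, and they do the same for homomorphic codes. The third shows that non-linear processing of the individual messages cannot close the gap. For sum codes we do not determine the best exponent; it lies between $1/2$ and $1$. Theorem~\ref{thm:net} gives the corresponding result for multiple-unicast networks.

Several ingredients are borrowed. The blocks $\G_0$ are graphs of Frankl--Wilson type, as in \cite{Alon,LS}. Bounding the minrank of a graph from below by a low-rank matrix for its complement is the method of \cite{Peeters,LS}. The use of integer-valued polynomials to move rank bounds between moduli goes back to \cite{FW}; see also \cite{Gopalan}. Composing codes along a lexicographic product is from \cite{BKL}.

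Our construction combines these so that a single integer matrix, with unit diagonal, obstructs every characteristic at once. Each block is easy to code in one characteristic and hard in all others. A non-linear code can change characteristic from one factor of a product to the next, whereas a fixed characteristic helps with at most one factor. The bound for sum codes comes from applying Pl\"unnecke's inequality to the same matrix.

Table~\ref{tab:summary} lists the objects and their properties. Section~\ref{ssec:prelim} gives the general tools, Sections~\ref{sec:G0} and~\ref{sec:G1} give the intermediate graphs, and Sections~\ref{sec:G2} and~\ref{sec:net} give the main results. Section~\ref{sec:open} lists some questions. Theorems are proved where they are stated, and lemmas are proved in the Appendix.

\begin{table}[ht]
\small\centering
\begin{tabular}{|p{11.3cm}r|}
\hline
\textbf{Graphs and Their Main Properties} & \textbf{Location}\\ \hline\hline
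\textbf{Graph} $\G_0(h,p)$ & Section~\ref{sec:G0}\\ \hline
$\cdot$ Has $2^{h^2}$ vertices and a binary code of length $(h^2+1)^{2h}$. & Lemma~\ref{lem:G0code}\\
$\cdot$ Needs rate $2^{h^2}/(h^2+1)^h$ in every characteristic other than $p$. & Corollary~\ref{cor:G0lin}\\ \hline\hline
\textbf{Graph} $\G_1(h)$ & Section~\ref{sec:G1}\\ \hline
$\cdot$ Lexicographic product of the $\G_0(h,p)$ over all primes $h<p\le2h$. & \\
$\cdot$ Has a binary code of length $2^{12h^2}$. & Lemma~\ref{lem:G1code}\\
$\cdot$ Has an interference matrix with diagonal $1$ and width $2^{8h^2}$. & Lemma~\ref{lem:G1matrix}\\ \hline\hline
\textbf{Graph} $\G_2(n)$ & Section~\ref{sec:G2}\\ \hline
$\cdot$ Has $n$ vertices and a binary code of length $n^{o(1)}$. & Theorem~\ref{thm:code}\\
$\cdot$ Homomorphic codes need rate $n^{1-o(1)}$. & Theorem~\ref{thm:hom}\\
$\cdot$ Sum codes need rate $n^{1/2-o(1)}$. & Theorem~\ref{thm:sum}\\ \hline\hline
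\textbf{Network} $\Net(n)$ & Section~\ref{sec:net}\\ \hline
$\cdot$ Has capacity $1$ and linear capacity $n^{-1+o(1)}$. & Theorem~\ref{thm:net}\\ \hline
\end{tabular}
\caption{The constructions. Here $h,n\ge2$ are integers and $p$ is a prime with $h<p\le2h$.}
\label{tab:summary}
\end{table}

\subsection{Preliminaries}\label{ssec:prelim}

All of our lower bounds come from matrices of the following kind.

\begin{definition}\label{def:matrix}
Let $D$, $R$, and $C$ be positive integers. An integer matrix $N$, with rows and columns indexed by the vertex set $V$ of $\G$, is an \textit{interference matrix} for $\G$ with \textit{diagonal} $D$, \textit{width} $R$, and \textit{height} $C$ if:
\begin{enumerate}[noitemsep]
\item $N(v,v)=D$ for all $v$.
\item $N(v,u)=0$ whenever $u$ and $v$ are adjacent.
\item There are sets $S_1,\dots,S_R\subseteq V$ such that every row of $N$ is an integer combination of their indicator vectors.
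\item $|N(v,u)|\le C$ for all $u$ and $v$.
\end{enumerate}
\end{definition}

The sets $S_j$ need not be distinct, so the width and the height may always be increased.

\begin{lemma}\label{lem:restrict}
If $\G'$ is an induced subgraph of $\G$, then $\ell(\G')\le\ell(\G)$ and $\blin(\G')\le\blin(\G)$. An interference matrix for $\G$ restricts to one for $\G'$ with the same diagonal, width, and height.
\end{lemma}

\begin{lemma}\label{lem:hom}
Let $\G$ have $n$ vertices and an interference matrix with diagonal $D$ and width $R$. If every message group of a homomorphic code for $\G$ has order relatively prime to $D$, then the code has rate at least $n/R$.
\end{lemma}

For subsets $A$ and $B$ of an Abelian group, $A+B$ denotes their sumset and $cB$ denotes the $c$-fold sumset $B+\dots+B$. The next lemma is Pl\"unnecke's inequality \cite{Plunnecke}; see \cite{Petridis} for a short proof in this generality.

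\begin{lemma}\label{lem:plunnecke}
Let $A$ and $B$ be finite non-empty subsets of an Abelian group with $|A+B|\le\kappa|A|$. For each positive integer $c$, there is a non-empty $A'\subseteq A$ with $|A'+cB|\le\kappa^c|A'|$.
\end{lemma}

\begin{lemma}\label{lem:sum}
Let $\G$ have $n$ vertices and an interference matrix with diagonal $1$, width $R$, height $C$, and no negative entries. Then $\bsum(\G)\ge\sqrt{n/(20CR)}$.
\end{lemma}

The \textit{lexicographic product} $\G[\HH]$ has as vertices the pairs $(a,b)$, with $a$ a vertex of $\G$ and $b$ a vertex of $\HH$. Two pairs $(a,b)$ and $(a',b')$ are adjacent if $a$ is adjacent to $a'$, or if $a=a'$ and $b$ is adjacent to $b'$. The following is the binary form of the submultiplicativity in \cite{BKL}.

\begin{lemma}\label{lem:lex}
For all graphs $\G$ and $\HH$, we have $\ell(\G[\HH])\le\ell(\G)\,\ell(\HH)$.
\end{lemma}

\section{The graph $\G_0(h,p)$}\label{sec:G0}

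Let $h\ge2$ be an integer, let $p$ be a prime with $h<p\le2h$, and put $s=h^2$. The vertex set of $\G_0(h,p)$ is $\{0,1\}^s$. Two distinct vertices $u$ and $v$ are adjacent if $p$ divides their Hamming distance $d(u,v)$. We will show that $\G_0(h,p)$ has
\begin{enumerate}[noitemsep]
\item a short code, which is linear over $\F_p$,
\item no short linear code in any other characteristic.
\end{enumerate}

\subsection{Short codes for $\G_0(h,p)$}

\begin{lemma}\label{lem:G0code}
$\ell(\G_0(h,p))\le(s+1)^{2h}$.
\end{lemma}

\subsection{Linear codes for $\G_0(h,p)$}

Let $k=\lfloor s/p\rfloor$. Since $h<p\le2h\le s$, we have $1\le k<h<p$. Define
\begin{equation}\label{eq:Np}
N_p(v,u)=\frac1{k!}\prod_{j=1}^{k}\bigl(jp-d(u,v)\bigr).
\end{equation}
The division by $k!$ is essential, because it removes every prime other than $p$ from the diagonal.

\begin{lemma}\label{lem:G0matrix}
$N_p$ is an interference matrix for $\G_0(h,p)$ with diagonal $p^k$, width $(s+1)^h$, and height $s^h$.
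\end{lemma}

\begin{example}\label{ex:block}
Let $h=4$, so that $s=16$ and $p\in\{5,7\}$. Writing $d=d(u,v)$, we have
\[
N_5(v,u)=\frac{(5-d)(10-d)(15-d)}{6},\qquad
N_7(v,u)=\frac{(7-d)(14-d)}{2}.
\]
For $d=0,1,\dots,5$, the entries of $N_5$ are $125,84,52,28,11,0$. The diagonals of the two matrices are $5^3$ and $7^2$.
\end{example}

\begin{corollary}\label{cor:G0lin}
Every linear code for $\G_0(h,p)$ over a field of characteristic other than $p$ has rate at least $2^s/(s+1)^h$.
\end{corollary}
\begin{proof}
The message groups have order relatively prime to $p^k$, so Lemmas~\ref{lem:hom} and~\ref{lem:G0matrix} apply.
\end{proof}

Two blocks already suffice against codes that use a single field. For $h\ge6$ there are at least two primes in $(h,2h]$ \cite{Ramanujan}.

\begin{theorem}\label{thm:union}
Let $h\ge6$, let $p$ and $p'$ be distinct primes in $(h,2h]$, and let $\G$ be the disjoint union of $\G_0(h,p)$ and $\G_0(h,p')$. Then $\G$ has $n=2^{s+1}$ vertices, and
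\[
\frac{\blin(\G)}{\ell(\G)}\ \ge\ \frac{n}{4(s+1)^{3h}}\ =\ \frac{n}{2^{O(\sqrt{\log n}\,\log\log n)}}.
\]
\end{theorem}
\begin{proof}
Coding the two components separately gives $\ell(\G)\le2(s+1)^{2h}$, by Lemma~\ref{lem:G0code}. The characteristic of any field differs from $p$ or from $p'$. Setting the messages of one component to zero turns a linear code for $\G$ into a linear code for the other component, over the same field and with no larger rate. Hence $\blin(\G)\ge2^s/(s+1)^h$, by Corollary~\ref{cor:G0lin}.
\end{proof}

The graph in Theorem~\ref{thm:union} still has a short homomorphic code, which uses $\F_p$ on one component and $\F_{p'}$ on the other. The next construction removes this possibility.

\section{The graph $\G_1(h)$}\label{sec:G1}

Let $h\ge2$, and let $p_1<\dots<p_t$ be all the primes in $(h,2h]$. By Bertrand's postulate, $t\ge1$. The vertices of $\G_1(h)$ are the tuples $v=(v_1,\dots,v_t)$ with each $v_i\in\{0,1\}^s$. Distinct vertices $u$ and $v$ are adjacent if $p_i$ divides $d(u_i,v_i)$, where $i$ is the first index with $u_i\ne v_i$. In other words,
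\[
\G_1(h)=\G_0(h,p_1)\bigl[\G_0(h,p_2)[\,\cdots[\G_0(h,p_t)]\cdots]\bigr].
\]

\begin{remark}\label{rem:size}
The graph $\G_1(h)$ has $2^{h^2t}$ vertices. The product $p_1\cdots p_t$ divides $\binom{2h}{h}$, so $h^t\le4^h$. Since $s+1\le h^3$, it follows that
\begin{equation}\label{eq:t}
t\le h,\qquad s^{t}\le2^{4h},\qquad (s+1)^t\le2^{6h}.
\end{equation}
\end{remark}

\subsection{Short codes for $\G_1(h)$}

\begin{lemma}\label{lem:G1code}
$\ell(\G_1(h))\le2^{12h^2}$.
\end{lemma}

This code works in $t$ rounds. Each round takes sums modulo one prime and writes the results in binary. The next round treats those bits as elements of a different prime field.

\subsection{Interference matrices for $\G_1(h)$}

\begin{lemma}\label{lem:G1matrix}
The graph $\G_1(h)$ has
\begin{itemize}[noitemsep]
\item[(a)] an interference matrix with diagonal $1$, width $2^{8h^2}$, and height $2^{5h^2}$,
\item[(b)] an interference matrix with diagonal $1$, width $2^{16h^2}$, height $2^{10h^2}$, and no negative entries.
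\end{itemize}
\end{lemma}

\begin{example}
We continue Example~\ref{ex:block}. Let $I$ be the identity matrix of order $2^{16}$. The Kronecker products $I\otimes N_7$ and $N_5\otimes I$ vanish on the edges of $\G_1(4)$, and their diagonals are $49$ and $125$. Hence
\[
-51\,(I\otimes N_7)+20\,(N_5\otimes I)
\]
is an interference matrix with diagonal $1$. Each term gives up on one of the $t$ factors, which costs little when $t$ is large.
\end{example}

\section{The graph $\G_2(n)$}\label{sec:G2}

For $n\ge2$, let $h\ge2$ be the least integer such that $\G_1(h)$ has at least $n$ vertices, and put
\[
\Delta=\Delta(n)=2^{h^2}.
\]
Let $\G_2(n)$ be the subgraph of $\G_1(h)$ induced by its first $n$ vertices in lexicographic order. Any other choice of $n$ vertices would serve equally well.

\begin{theorem}\label{thm:main}
For each $n\ge2$, the graph $\G_2(n)$ has:
\begin{enumerate}[noitemsep]
\item a binary code of length $\Delta^{12}$,
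\item no homomorphic code, and so no linear code, of rate less than $n/\Delta^{8}$,
\item no sum code of rate less than $\sqrt n/\Delta^{14}$.
\end{enumerate}
Moreover, $\Delta=2^{O((\log n\,\log\log n)^{2/3})}=n^{o(1)}$.
\end{theorem}
\begin{proof}
These four statements are Theorems~\ref{thm:code}, \ref{thm:hom}, \ref{thm:sum}, and~\ref{thm:delta}.
\end{proof}

\subsection{Short codes for $\G_2(n)$}

\begin{theorem}\label{thm:code}
$\ell(\G_2(n))\le\Delta^{12}$.
\end{theorem}
\begin{proof}
The graph $\G_2(n)$ is an induced subgraph of $\G_1(h)$, so the bound follows from Lemmas~\ref{lem:restrict} and~\ref{lem:G1code}.
\end{proof}

\subsection{Linear and homomorphic codes for $\G_2(n)$}

\begin{theorem}\label{thm:hom}
$\blin(\G_2(n))\ge\bhom(\G_2(n))\ge n/\Delta^{8}$.
\end{theorem}
\begin{proof}
By Lemmas~\ref{lem:restrict} and~\ref{lem:G1matrix}(a), $\G_2(n)$ has an interference matrix with diagonal $1$ and width $\Delta^8$. Every group order is relatively prime to $1$, so Lemma~\ref{lem:hom} applies to every homomorphic code.
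\end{proof}

\begin{remark}
For linear codes, the map $\Psi$ in the proof of Lemma~\ref{lem:hom} is linear and injective. Comparing dimensions instead of cardinalities gives the same bound over infinite fields. Thus the minrank and the fractional Haemers bound of $\G_2(n)$ are at least $n/\Delta^8$ over every field.
\end{remark}

\subsection{Sum codes for $\G_2(n)$}

\begin{theorem}\label{thm:sum}
$\bsum(\G_2(n))\ge\sqrt n/\Delta^{14}$.
\end{theorem}
\begin{proof}
By Lemmas~\ref{lem:restrict} and~\ref{lem:G1matrix}(b), we may apply Lemma~\ref{lem:sum} with $R=\Delta^{16}$ and $C=\Delta^{10}$. This gives $\bsum(\G_2(n))\ge\sqrt n/(\sqrt{20}\,\Delta^{13})$. Finally, $\sqrt{20}\le\Delta$, since $h\ge2$.
\end{proof}

\subsection{Size of $\Delta(n)$}

\begin{theorem}\label{thm:delta}
$\log\Delta(n)=O\bigl((\log n\,\log\log n)^{2/3}\bigr)$.
\end{theorem}
\begin{proof}
We may assume $n$ is large, so that $h\ge3$. Let $t'$ be the number of primes in $(h-1,2h-2]$. By the prime number theorem, $t'=\Omega(h/\log h)$. By the minimality of $h$ and Remark~\ref{rem:size}, we have $(h-1)^2t'<\log_2n$. Hence $h^3/\log h=O(\log n)$. This implies $\log h=O(\log\log n)$, and therefore $h^3=O(\log n\,\log\log n)$. The result follows since $\log_2\Delta=h^2$.
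\end{proof}

\section{The network $\Net(n)$}\label{sec:net}

We use the network model of \cite{DFZ}. In a \textit{$(k,m)$ solution} over an alphabet $\mathcal A$, each message consists of $k$ symbols, each edge carries $m$ symbols, and each receiver recovers its demand. The \textit{capacity} is the supremum of $k/m$ over all solutions. By the \textit{linear capacity} we mean the supremum over all linear solutions, over all finite module alphabets. These include all finite fields and rings.

Let $b=\Delta(n)^{12}$. For each vertex $v$ of $\G_2(n)$, the network $\Net(n)$ has a source $s_v$ that generates $x_v$ and a receiver $r_v$ that demands $x_v$. There are two further nodes $a$ and $a'$. The edges are:
\begin{itemize}[noitemsep]
\item[--] one edge from each $s_v$ to $a$,
\item[--] $b$ parallel edges from $a$ to $a'$, and $b$ parallel edges from $a'$ to each $r_v$,
\item[--] one edge from $s_u$ to $r_v$ whenever $u$ and $v$ are adjacent in $\G_2(n)$.
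\end{itemize}
Thus $\Net(n)$ is a multiple-unicast network with $n$ sessions and $2n+2$ nodes.

\begin{theorem}\label{thm:net}
For each $n\ge2$, the network $\Net(n)$ has:
\begin{itemize}[noitemsep]
\item[(a)] a $(1,1)$ solution over the binary alphabet, and capacity $1$,
\item[(b)] linear capacity between $1/n$ and $\Delta^{20}/n=n^{-1+o(1)}$.
\end{itemize}
\end{theorem}
\begin{proof}
Let each source send its message on all of its edges. Let $a$ compute the codeword of Theorem~\ref{thm:code}, and let $a'$ forward it. This is a binary $(1,1)$ solution. Every path from $s_v$ to $r_v$ uses the single edge from $s_v$ to $a$, so the capacity is at most $1$. This proves (a).

Routing the $n$ sessions one at a time gives a linear $(1,n)$ solution. For the upper bound in (b), consider a linear $(k,m)$ solution over a module $\mathcal A$. The contents of the edges from $a$ to $a'$ define a group homomorphism $E:(\mathcal A^k)^n\to\mathcal A^{mb}$. The inputs of $r_v$ are functions of $E(x)$ and of the messages of the neighbors of $v$. Hence $E$ is a homomorphic code for $\G_2(n)$ of rate at most $mb/k$. By Theorem~\ref{thm:hom}, $mb/k\ge n/\Delta^8$, so $k/m\le\Delta^{20}/n$.
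\end{proof}

The exponent in Theorem~\ref{thm:net} is best possible. In any network with $n$ unicast sessions and capacity $c$, each session has at least $c$ edge-disjoint paths. Routing the sessions one at a time therefore achieves at least $c/n$.

\section{Open Questions}\label{sec:open}

\begin{enumerate}
\item Are there graphs with $\beta(\G)=n^{o(1)}$ and $\bsum(\G)=n^{1-o(1)}$? The square root in Lemma~\ref{lem:sum} arises because its proof keeps only a fraction of the receivers, inversely proportional to the rate.
\item Can $\blin(\G)/\beta(\G)$, or $\bhom(\G)/\beta(\G)$, be as large as $n/(\log n)^{O(1)}$?
\item Does Theorem~\ref{thm:hom} extend to group codes in which the messages and the codeword are cosets of arbitrary, not necessarily normal, subgroups of a finite group?
\end{enumerate}

\appendix
\section*{Appendix - Proofs of Lemmas}

\subsection*{Proofs of Lemmas in Section~\ref{sec:intro}}

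\begin{proof}[Proof of Lemma~\ref{lem:restrict}]
Set the messages of the deleted vertices to zero. A binary code remains binary of the same length, and a linear code remains linear and gains no codewords. For the matrix, delete the corresponding rows and columns, and intersect each $S_j$ with the remaining vertex set.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hom}]
Let $X=\prod_vX_v$, and let $E$ be a homomorphic code on $X$. Comparing an element $y\in\ker E$ with the identity of $X$ shows that
\begin{equation}\label{eq:ker}
\text{if $y_u$ is the identity for all neighbors $u$ of $v$, then $y_v$ is the identity.}
\end{equation}

Let $Z=\prod_vZ_v$, where $Z_v$ is the center of $X_v$. Take $y\in\ker E$ and $g\in X_v$, and regard $g$ as an element of $X$. The commutator of $y$ and $g$ lies in $\ker E$ and is trivial in every coordinate other than $v$. By \eqref{eq:ker} it is trivial, so $y_v\in Z_v$. Hence $\ker E\subseteq Z$, and
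\begin{equation}\label{eq:center}
|\mathrm{im}\,E|=\frac{|X|}{|Z|}\,|E(Z)|.
\end{equation}

Write $Z$ and $E(Z)$ additively. For $z\in Z$ and $S\subseteq V$, let $z|_S$ be obtained from $z$ by setting the coordinates outside $S$ to zero. With $S_1,\dots,S_R$ as in Definition~\ref{def:matrix}, define the homomorphism
\[
\Psi:Z\to E(Z)^R,\qquad \Psi(z)=\bigl(E(z|_{S_1}),\dots,E(z|_{S_R})\bigr).
\]
Suppose $\Psi(z)=0$, and fix $v$. Write row $v$ of $N$ as $\sum_ja_j\mathbf 1_{S_j}$ with integers $a_j$. Then
\[
y=\sum_ja_j\,z|_{S_j}
\]
lies in $\ker E$, and $y_u=N(v,u)\,z_u$ for all $u$. So $y$ vanishes at the neighbors of $v$, and \eqref{eq:ker} gives $Dz_v=y_v=0$. Since $|Z_v|$ is relatively prime to $D$, we get $z_v=0$.

Thus $\Psi$ is injective, and $|E(Z)|^R\ge|Z|$. By \eqref{eq:center},
\[
|\mathrm{im}\,E|^R\ \ge\ \frac{|X|}{|Z|}\,|Z|\ =\ |X|\ \ge\ \bigl(\min_v|X_v|\bigr)^n.\qedhere
\]
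\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sum}]
Let $E(x)=\sum_v\phi_v(x_v)$ be a sum code, and let $q=\min_v|X_v|$. Shrinking every $X_v$ to $q$ elements does not increase the rate, so we assume $|X_v|=q$ for all $v$. Subtracting a constant from each $\phi_v$, we also assume that $0\in\phi_v(X_v)$. Logarithms and entropies in this proof are to base $q$.

The rate is $L=\log|\mathrm{im}\,E|$. Varying one message while fixing the others shows that $L\ge1$. For $S\subseteq V$, let
\[
\Sigma(S)=\sum_{u\in S}\phi_u(X_u),\qquad \Sigma(\varnothing)=\{0\}.
\]
If $S\subseteq S'$, then $\Sigma(S)\subseteq\Sigma(S')$. Also $\Sigma(V)=\mathrm{im}\,E$.

Let $J_v$ be the set of vertices other than $v$ that are not adjacent to $v$. Suppose $\phi_v(x_v)+w=\phi_v(x_v')+w'$ with $w,w'\in\Sigma(J_v)$. Then two message vectors with entries $x_v$ and $x_v'$ at $v$ have the same codeword and agree at all neighbors of $v$. So $x_v=x_v'$, and then $w=w'$. In other words,
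\begin{equation}\label{eq:direct}
(x_v,w)\longmapsto\phi_v(x_v)+w\quad\text{is injective on } X_v\times\Sigma(J_v).
\end{equation}

We first select a set of receivers whose mutual interference is nearly absorbed by the interference from other vertices. Let $K=\lceil4CL\rceil$, so that $K\le5CL$. Place each vertex independently and uniformly at random in one of the classes $W_1,\dots,W_K$. For $0\le i\le K$, define
\[
A_{v,i}=\Sigma\bigl(J_v\cap(W_1\cup\dots\cup W_i)\bigr),
\]
and for $1\le i\le K$, define
\[
\gamma_{v,i}=\log|A_{v,i}|-\log|A_{v,i-1}|.
\]
The numbers $\gamma_{v,1},\dots,\gamma_{v,K}$ are non-negative and have sum at most $L$. They are independent of the index $i(v)$ of the class containing $v$, because $v\notin J_v$. Hence $\gamma_{v,i(v)}$ has expectation at most $L/K\le1/(4C)$.

Call $v$ \textit{good} if $\gamma_{v,i(v)}\le1/(2C)$. By Markov's inequality, each vertex is good with probability at least $1/2$. We may therefore fix the classes, and an index $i$, so that $W=W_i$ contains at least $n/(2K)$ good vertices.

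Now let the messages be independent and uniformly distributed, and put $Y_u=\phi_u(x_u)$. With $S_1,\dots,S_R$ as in Definition~\ref{def:matrix}, let
\[
P=(P_1,\dots,P_R),\qquad P_j=\sum_{u\in S_j\cap W}Y_u.
\]
Each $P_j$ takes values in $\mathrm{im}\,E$, so
\begin{equation}\label{eq:HP}
H(P)\le RL.
\end{equation}

Fix a good vertex $v\in W$, and let
\[
U=\sum_{u\in J_v\cap W}N(v,u)\,Y_u.
\]
By Definition~\ref{def:matrix},
\begin{equation}\label{eq:YU}
Y_v+U=\sum_{u\in W}N(v,u)\,Y_u\quad\text{is an integer combination of } P_1,\dots,P_R.
\end{equation}
Let $B=\Sigma(J_v\cap W)$. Since $0\le N(v,u)\le C$, we can write
\[
U=\sum_{c=1}^{C}\ \sum_{\substack{u\in J_v\cap W\\ N(v,u)\ge c}}Y_u,
\]
so $U$ takes values in the sumset $CB$.

Since $v$ is good, $|A_{v,i-1}+B|=|A_{v,i}|\le q^{1/(2C)}|A_{v,i-1}|$. By Lemma~\ref{lem:plunnecke}, there is a non-empty $A'\subseteq A_{v,i-1}\subseteq\Sigma(J_v)$ with
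\begin{equation}\label{eq:Aprime}
|A'+CB|\le q^{1/2}|A'|.
\end{equation}
Let $T$ be uniformly distributed on $A'$ and independent of the messages. The variables $x_v$, $U$, and $T$ are mutually independent, and
\begin{align*}
I(x_v;P)&\ge I(x_v;Y_v+U) &&\from{\eqref{eq:YU}}\\
&\ge I(x_v;Y_v+U+T) &&\from{data processing}\\
&=H(Y_v+U+T)-H(U+T)\\
&\ge H(Y_v+T)-\log|A'+CB| &&\from{independence and $U\in CB$}\\
&\ge\bigl(1+\log|A'|\bigr)-\bigl(\tfrac12+\log|A'|\bigr) &&\from{\eqref{eq:direct}, \eqref{eq:Aprime}}\\
&=\tfrac12.
\end{align*}

Finally, we sum over the good vertices in $W$:
\begin{align*}
\frac{n}{4K}&\le\sum_{v\in W}I(x_v;P)\le H(P) &&\from{independence of the messages}\\
&\le RL &&\from{\eqref{eq:HP}}.
\end{align*}
Therefore $n\le4KRL\le20CRL^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lex}]
For each vertex $a$ of $\G$, encode the messages at the vertices $(a,\cdot)$ with a shortest binary code for $\HH$. Call the result $y_a\in\{0,1\}^{\ell(\HH)}$. For each bit position $j$, encode the $j$th bits of all the strings $y_a$ with a shortest binary code for $\G$. Broadcast these $\ell(\HH)$ codewords.

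Receiver $(a,b)$ knows every message at $(a',\cdot)$ for each neighbor $a'$ of $a$, so it can compute $y_{a'}$. It then decodes each bit of $y_a$. It also knows the message at $(a,b')$ for each neighbor $b'$ of $b$, so it can decode its own message from $y_a$.
\end{proof}

\subsection*{Proofs of Lemmas in Section~\ref{sec:G0}}

For $u\in\{0,1\}^s$ and $S\subseteq\{1,\dots,s\}$, write $u^S$ for the product of the coordinates of $u$ indexed by $S$. There are at most $(s+1)^r$ sets $S$ with $|S|\le r$.

A polynomial of degree at most $r$ agrees on $\{0,1\}^s$ with a linear combination of the $u^S$ with $|S|\le r$. If its values $f(u)$ on $\{0,1\}^s$ are integers, then so are the coefficients, since the coefficient of $u^S$ is
\begin{equation}\label{eq:mobius}
\sum_{S'\subseteq S}(-1)^{|S\setminus S'|}f(\mathbf 1_{S'}).
\end{equation}
For fixed $v$, the distance $d(u,v)$ is a polynomial of degree one in the coordinates of $u$.

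\begin{proof}[Proof of Lemma~\ref{lem:G0code}]
Regard each message bit as an element of $\F_p$, and broadcast
\[
\sum_u u^S\,x_u\in\F_p\qquad\text{for all $S$ with $|S|\le p-1$}.
\]
For fixed $v$, the function $1-d(u,v)^{p-1}$ is an integer combination of these $u^S$. Modulo $p$, it equals $1$ if $p$ divides $d(u,v)$ and $0$ otherwise. So receiver $v$ can compute the sum, in $\F_p$, of $x_v$ and the messages of its neighbors, and hence $x_v$.

At most $(s+1)^{p-1}$ elements of $\F_p$ are sent, each using $\lceil\log_2p\rceil\le s+1$ bits. The length is at most $(s+1)^p\le(s+1)^{2h}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:G0matrix}]
Since $k<p$, there is an integer $\bar p$ with $p\bar p\equiv1\pmod{k!}$. For every integer $d$,
\[
\bar p^{\,k}\prod_{j=1}^k(jp-d)\ \equiv\ \prod_{j=1}^k(j-\bar pd)\ \equiv\ 0\pmod{k!},
\]
because a product of $k$ consecutive integers is divisible by $k!$. As $\bar p$ is invertible modulo $k!$, the entries in \eqref{eq:Np} are integers.

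Putting $d(u,v)=0$ in \eqref{eq:Np} gives the diagonal $p^k$. If $u$ and $v$ are adjacent, then $d(u,v)=jp$ for some $1\le j\le k$, so $N_p(v,u)=0$.

For fixed $v$, the entry $N_p(v,u)$ is an integer-valued polynomial of degree at most $k$ in the coordinates of $u$. By \eqref{eq:mobius}, row $v$ is an integer combination of the $0/1$ vectors $(u^S)_u$ with $|S|\le k$. There are at most $(s+1)^h$ of these.

Finally, $jp$ and $d(u,v)$ both lie in $[0,s]$, so $|N_p(v,u)|\le s^k\le s^h$.
\end{proof}

\subsection*{Proofs of Lemmas in Section~\ref{sec:G1}}

\begin{proof}[Proof of Lemma~\ref{lem:G1code}]
We have
\begin{align*}
\ell(\G_1(h))&\le\prod_{i=1}^t\ell(\G_0(h,p_i)) &&\from{Lemma~\ref{lem:lex}}\\
&\le(s+1)^{2ht} &&\from{Lemma~\ref{lem:G0code}}\\
&\le2^{12h^2} &&\from{\eqref{eq:t}}.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:G1matrix}]
Let $q_i=p_i^{\lfloor s/p_i\rfloor}$ be the diagonal of $N_{p_i}$. Then $1<q_i\le s^h$. Put $Q=q_1\cdots q_t$. For $j=1,\dots,t$, define
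\[
M_j(v,u)=\begin{cases}\displaystyle\prod_{i\ne j}N_{p_i}(v_i,u_i)&\text{if } u_j=v_j,\\[2ex] 0&\text{otherwise.}\end{cases}
\]

Suppose $u$ and $v$ are adjacent, and let $i$ be the first index at which they differ. If $i=j$, then $M_j(v,u)=0$ by definition. If $i\ne j$, then $N_{p_i}(v_i,u_i)=0$, so again $M_j(v,u)=0$.

Each row of $M_j$ is a Kronecker product of $t-1$ rows of the matrices $N_{p_i}$ and one row of the identity matrix of order $2^s$. A Kronecker product of $0/1$ vectors is a $0/1$ vector. By Lemma~\ref{lem:G0matrix}, $M_j$ is therefore an interference matrix for $\G_1(h)$ with diagonal $Q/q_j$, width $2^s(s+1)^{ht}$, and height $s^{h(t-1)}$.

The $q_j$ are pairwise relatively prime. Choose integers $0\le c_j<q_j$ with $c_jQ/q_j\equiv1\pmod{q_j}$. Then
\[
\sum_jc_jQ/q_j=1+\mu Q
\]
for some integer $\mu$ with $0\le\mu<t$. After replacing $c_1$ by $c_1-\mu q_1$, we have
\[
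\sum_{j=1}^tc_j\,\frac Q{q_j}=1\qquad\text{and}\qquad|c_j|\le t\,s^h\quad(j=1,\dots,t).
\]
Hence $N=\sum_jc_jM_j$ is an interference matrix with diagonal $1$. Its width and height are bounded by
\begin{align*}
t\,2^s(s+1)^{ht}&\le2^{h^2}\,2^{h^2}\,2^{6h^2}=2^{8h^2} &&\from{\eqref{eq:t}}\\
t^2s^{ht}&\le2^{h^2}\,2^{4h^2}=2^{5h^2} &&\from{\eqref{eq:t}},
\end{align*}
respectively. This proves (a).

For (b), square every entry of $N$. The result has no negative entries, has diagonal $1$ and height $2^{10h^2}$, and vanishes on the edges. If the rows of $N$ are integer combinations of the vectors $\mathbf 1_{S_j}$, then the new rows are integer combinations of the vectors $\mathbf 1_{S_j\cap S_{j'}}$. So the new matrix has width $2^{16h^2}$.
\end{proof}

\end{document}
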